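# Simple ℤ-graded Lie algebras have polynomial or exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mathieu classified the simple ℤ-graded Lie algebras of polynomial growth over an algebraically closed field of characteristic zero. We prove that every other simple ℤ-graded Lie algebra with finite-dimensional components grows at least exponentially. Thus intermediate growth does not occur, and Mathieu's list is complete under any subexponential growth bound. For finitely generated algebras, the dichotomy also holds for Lie superalgebras and in positive characteristic.

## 1. Introduction

The ground field $K$ is algebraically closed. A *graded* Lie algebra or superalgebra is a ℤ-graded one, $L=\bigoplus L_n$, with $\dim L_n<\infty$ for all $n$. If the odd part is nonzero, we assume $\operatorname{char}K\ne2,3$, and "homogeneous" and "graded subspace" refer to both degree and parity. We call $L$ *graded-simple* if $[L,L]\neq0$ and its only graded ideals are $0$ and $L$.

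For a graded space $V$ and an interval $I$, put $V_I=\bigoplus_{n\in I}V_n$ and $V[m]=V_{[-m,m]}$. We say that $L$ has

- *polynomial growth* if $\dim L[m]=O(m^k)$ for some $k$;
- *exponential growth* if, for some $\lambda>1$, $\dim L[m]\ge\lambda^m$ for all large $m$.

A graded space is *two-sided* if its support is unbounded both above and below, and *one-sided* otherwise.

### Previous results

The following theorem was conjectured by Kac, who proved it under extra hypotheses [K1]. Mathieu proved it for bounded dimensions in [M1] and in general in [M2]. For the one-sided case and its gradings, see also [Y].

**Mathieu's theorem.** *In characteristic $0$, a graded-simple Lie algebra of polynomial growth is one of the following:*

1. *a finite-dimensional simple Lie algebra;*
2. *a loop algebra $\bigoplus_n\mathfrak g_{n\bmod k}\otimes t^n$, where $\mathfrak g$ is finite-dimensional, simple and $\mathbb Z/k$-graded;*
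3. *an algebra of polynomial vector fields of Cartan type $W,S,H$ or $K$, graded by giving the standard variables nonzero weights of the same sign;*
4. *the Witt algebra $\operatorname{Der}K[t,t^{-1}]$, with $\deg t\ne0$.*

Kac–Moody algebras of indefinite type give examples of exponential growth. This leaves the question whether anything lies in between.

To my knowledge, the answer was known only under hypotheses on the root system, such as weak integrability or rank one. In particular, Mathieu's treatment of rank one with a real root needs only subexponential growth [M2, Prop. 8.9]. Andruskiewitsch and Mathieu [AM, §5] deduce that a finitely generated algebra of that class is $\mathfrak{sl}_2$, $\operatorname{Der}K[t]$ or the Witt algebra, or else contains a nonabelian free Lie algebra.

If infinite-dimensional components are allowed, Greenfeld [G] has constructed finitely generated simple ℤ-graded Lie algebras of intermediate word growth.

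### New results

**Theorem A.** *Let $\operatorname{char}K=0$. Every graded-simple Lie algebra either is on Mathieu's list or has exponential growth.*

There is no assumption on roots or on generators.

**Theorem B.** *In any characteristic, a finitely generated graded-simple Lie algebra or superalgebra has polynomial or exponential growth. If it is two-sided and does not have exponential growth, then $\dim L[m]=O(m^{15})$.*

The proof of Theorem B uses no classification result.

Theorem B also applies to superconformal algebras. Consider a simple complex Lie superalgebra that contains the Witt algebra and is graded by the integer eigenvalues of $\operatorname{ad}(t\,d/dt)$. Chen, Liu and Yang [CLY, Theorems 1.2–1.4] prove that polynomial growth forces it onto the amended Kac–van de Leur list of Witt, special, contact and Cheng–Kac algebras. They also give a finitely generated example of exponential growth. Together with Theorem B, their result gives the following.

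**Corollary C.** *A finitely generated superalgebra of this kind either is on the amended Kac–van de Leur list or has exponential growth.*

### Method

The starting point is the method of Su, Zhang and Zhao [SZZ], which is in the spirit of Kac's local Lie algebras. They regard the bracket of two opposite components as an equivariant pairing with values in the Virasoro algebra. From this pairing alone they compute double brackets and prove that the next component is nonzero (their (3.5) and (3.26)).

We let all of $L$ play the role of the Virasoro algebra, and use the distant components $L_n$ and $L_{-n}$ as the opposite pair. The same computation then shows that the rank of the pairing is roughly squared when $n$ is doubled (§3). So either growth is exponential or these ranks are bounded. Such ranks were used by Mathieu in rank one; see [AM, §5].

In §4 we show that bounded ranks force polynomial growth. In §5 we remove finite generation.

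## 2. Preliminaries

If $D_1,\dots,D_k$ are homogeneous derivations and $x$ is homogeneous, then $[D,\operatorname{ad}x]=\operatorname{ad}(Dx)$ gives

$$\operatorname{ad}(D_k\cdots D_1x)=\sum\pm\,w'\circ\operatorname{ad}x\circ w''. \tag{1}$$

There are $2^k$ terms, and $w',w''$ are products of complementary subfamilies of the $D_i$.

A set $\Omega$ of homogeneous operators on a graded space $V$ acts *irreducibly* if $0$ and $V$ are the only invariant graded subspaces. A *word* is a product of elements of $\Omega$, possibly empty.

**Lemma 1.** *Let $V$ have finite-dimensional components, and let $\Omega$ act irreducibly.*

(a) *For each $c$ there is a finite set $F$ of words such that $V[c]\subset\operatorname{span}Fx$ for every nonzero homogeneous $x\in V[c]$.*

(b) *The action remains irreducible over every extension field of $K$.*

(c) *If $V$ is two-sided and the degrees of $\Omega$ lie in $[-d,d]$, then every set of $d$ consecutive integers meets the support of $V$.*

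*Proof.* Let $V',V''$ be nonzero components of fixed degree and parity. For a finite set $F$ of words mapping $V'$ to $V''$, let $Z_F$ be the set of $x\in V'$ such that $Fx$ does not span $V''$. It is defined by the vanishing of minors, and $\bigcap_FZ_F=\{0\}$. By Noetherianity, $Z_F=\{0\}$ for some $F$. This gives (a), and the Nullstellensatz gives (b).

For (c), the part of $V$ below a gap of length $d$ would be invariant. ∎

**Lemma 2.** *A one-sided graded-simple Lie superalgebra has polynomial growth.*

*Proof.* Say $L$ has a lowest degree $\ell$. For nonzero homogeneous $x$ we have $L=U(L_{\ge0})U(L_{<0})x$, so $U(L_{<0})x$ has a nonzero component of degree $\ell$. Hence $L_n$ embeds in $\operatorname{Hom}(U(L_{<0})_{\ell-n},L_\ell)$. Since $\dim L_{<0}<\infty$, this gives a polynomial bound. ∎

A *functional* will mean a linear form supported on one component of fixed degree and parity. For a functional $f$ and homogeneous $a,b\in L$, define

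$$r_f(n)=\text{rank of }(x,y)\mapsto f([x,y])\text{ on }L_n\times L,$$

$$s_{f,a,b}(n)=\text{rank of }(x,y)\mapsto f([[a,x],[b,y]])\text{ on }L_n\times L.$$

We say that $L$ has *bounded ranks* if $\bar r(f):=\sup_nr_f(n)$ is finite for every $f$. For homogeneous $a$, the Jacobi identity gives

$$r_{f\circ\operatorname{ad}a}(n)\le r_f(n+\deg a)+r_f(n). \tag{2}$$

**Lemma 3.** *Let $L$ be graded-simple, and let $f\neq0$ and $g$ be functionals. There is $C$ such that $r_g(n)\le C\max_{|j-n|\le C}r_f(j)$ for all $n$.*

*Proof.* The common kernel of the functionals $f\circ\operatorname{ad}a_1\circ\cdots\circ\operatorname{ad}a_k$, $k\ge0$, is a proper graded ideal, so it is zero. Hence $g$ is a linear combination of them. Apply (2). ∎

## 3. The rank is squared when the degree is doubled

In this section $L$ is a graded-simple Lie superalgebra, not necessarily finitely generated, and $U=U(L)$.

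Let $\xi,\eta$ be symbols with assigned degrees and parities. Let $P=U\xi\otimes U\eta$ be the tensor product of the free modules they generate. It carries two supercommuting actions of $L$:

$$a^{(1)}(p_1\otimes p_2)=ap_1\otimes p_2,\qquad a^{(2)}(p_1\otimes p_2)=(-1)^{|a||p_1|}p_1\otimes ap_2 .$$

A *pairing* is a linear map $h:P\to L$, preserving degree and parity, such that

$$h(a^{(1)}p+a^{(2)}p)=[a,h(p)].$$

For pairings $h,h'$ and homogeneous $p,q\in P$, put

$$\Phi_{h,h'}(p,q)=h'\big(h(p)^{(2)}q\big)+(-1)^{|p||q|}\,h\big(h'(q)^{(2)}p\big).$$

**Lemma 4.** *If $\Phi_{h,h}=0$, then $h(a^{(1)}b^{(2)}p)=0$ for all $a,b\in L$ and $p\in P$.*

*Proof.* We may assume $h\ne0$. Its image is a graded ideal, so $h$ is onto.

If $h(p)=0$, then $\Phi_{h,h}(p,q)=0$ for all $q$ gives $h(a^{(2)}p)=0$ for all $a$. So $\ker h$ is stable under the second action, and by equivariance under the first. Thus $L=P/\ker h$ carries two supercommuting representations $\rho_1,\rho_2$ of $L$ with $\rho_1+\rho_2=\operatorname{ad}$. We must show that $\rho_1(a)\rho_2(b)=0$.

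The rest of the argument is multilinear. We write it for even elements; in general one inserts the Koszul signs.

The equation $\Phi_{h,h}=0$ says that $\rho_2(a)b=-\rho_2(b)a$. Hence also $\rho_1(a)b=-\rho_1(b)a$. The expression

$$\rho_1(a)\rho_2(b)c=\rho_2(b)\rho_1(a)c$$

is therefore skew in $(b,c)$ and in $(a,c)$, and so in $(a,b)$. That is,

$$\rho_1(a)\rho_2(b)=-\rho_1(b)\rho_2(a).$$

Put $\theta(a,b,c,z)=\rho_1(a)\rho_1(b)\rho_1(c)\rho_2(z)$. The factor $\rho_2(z)$ can be moved next to any other factor. So $\theta$ changes sign when $z$ is exchanged with $a$, $b$ or $c$, and is therefore skew in all four variables. Consequently

$$\rho_1([a,[b,c]])\rho_2(z)=\theta(a,b,c,z)-\theta(a,c,b,z)-\theta(b,c,a,z)+\theta(c,b,a,z)=0 .$$

Since $L=[L,[L,L]]$, the lemma follows. ∎

**Proposition 5.** *Fix functionals $f\ne0$ and $g$, and homogeneous $a,b\in L$. There is a constant $C$ with the following property. If $s=s_{g,a,b}(n)\ge C$, then $r_f(n')\ge s^2/C$ for some $n'$ with $|n'-2n|\le C$.*

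*Proof.* The form $B(x,y)=g([[a,x],[b,y]])$ pairs $L_n$ with $L_{\varepsilon-n}$, where $\varepsilon$ does not depend on $n$. It has rank at least $s/2$ on $X\times Y$ for suitable parity components $X\subset L_n$ and $Y\subset L_{\varepsilon-n}$. There are only two choices of parities, so we may fix one.

Give $\xi,\eta$ these parities, and degrees $0,\varepsilon$. Each $(x,y)\in X\times Y$ defines a pairing

$$h_{x,y}(u\xi\otimes v\eta)=[ux,vy].$$

All constants below are independent of $n$.

**Step 1: a finite test.** There is a finite set $\Sigma$ of pairs $(p,q)$ of homogeneous decomposable tensors with this property: every pairing $h$ with $g(h(a\xi\otimes b\eta))=1$ satisfies $\Phi_{h,h}(p,q)\ne0$ for some $(p,q)\in\Sigma$.

To see this, choose a basis of $P$ consisting of homogeneous decomposable tensors. Treat the coordinates of the values of $h$ on this basis as indeterminates. Equivariance, the normalization, and the conditions $\Phi_{h,h}(p,q)=0$ are polynomial equations. By Lemmas 1(b) and 4, they have no common solution in any extension field of $K$. So they generate the unit ideal, and finitely many of them already do.

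Choose finite-dimensional graded subspaces $U'\subset U$ and $E'\subset L$ such that

- all tensors occurring in $\Sigma$ lie in $U'\xi\otimes U'\eta$;
- $h(U'\xi\otimes U'\eta)\subset E'$ for every pairing $h$.

The second choice is possible because pairings preserve degree. Put $U''=U'+E'U'$.

**Step 2: independent pairs.** We choose $(x_i,y_i)\in X\times Y$ for $1\le i\le t$ so that

$$B(x_i,y_i)=1,\qquad[U'x_i,U''y_j]=0\quad(i\ne j). \tag{3}$$

The brackets in (3) lie in a fixed finite-dimensional subspace of $L$. Hence each pair already chosen imposes at most $C_1$ linear conditions on the next $x$, and at most $C_1$ on the next $y$. These conditions lower the rank of $B$ by at most $2C_1$. We can therefore continue until $t\ge s/(4C_1)$. Put $h_i=h_{x_i,y_i}$.

**Step 3: many pairs interact.** For $(p,q)\in\Sigma$, the value $\Phi_{h,h'}(p,q)$ depends bilinearly on the restrictions of $h,h'$ to $U'\xi\otimes U''\eta$. These restrictions lie in a space of fixed finite dimension $C_2$.

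Call a two-element set $\{i,j\}$ *active* if $\Phi_{h_i,h_j}$ or $\Phi_{h_j,h_i}$ is nonzero somewhere on $\Sigma$. By Step 1, each $\Phi_{h_i,h_i}$ is nonzero somewhere on $\Sigma$. So if a set of indices contains no active pair, the corresponding restrictions are linearly independent. Thus any $C_2+1$ indices contain an active pair. By averaging, if $t>C_2$ there are at least $\binom t2/\binom{C_2+1}2$ active pairs.

By the pigeonhole principle, there are $(p,q)\in\Sigma$, a functional $g'$ from a fixed finite set, and a set $G$ of at least $t^2/C_3$ ordered pairs such that

$$g'(\Phi_{h_i,h_j}(p,q))\ne0\qquad\text{for }(i,j)\in G.$$

We take the underlying two-element sets of the members of $G$ to be distinct.

**Step 4: double brackets.** Write $p=u\xi\otimes v\eta$ and $q=u'\xi\otimes v'\eta$. Put

$$X_{ij}=[u'x_j,ux_i],\qquad Y_{ij}=[vy_i,v'y_j].$$

Whenever $[x,y']=[x',y]=0$, the Jacobi identity gives

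$$[[x',x],[y,y']]=[x',[[x,y],y']]+(-1)^{|x||x'|+|y||y'|}[x,[[x',y'],y]].$$

Take $(x,y,x',y')=(ux_i,vy_i,u'x_j,v'y_j)$. We obtain

$$[X_{ij},Y_{ij}]=(-1)^{|x'||p|}\,\Phi_{h_i,h_j}(p,q).$$

Now suppose $\{i,j\}\ne\{k,l\}$. One of the two factors of $X_{ij}$, say $z$, has its index outside $\{k,l\}$. Let $z'$ be the other factor. By (3), $[z,Y_{kl}]=0$. By the Jacobi identity,

$$[z',Y_{kl}]\in E'U'y_k+E'U'y_l,$$

and this space commutes with $z$ by (3). Hence $[X_{ij},Y_{kl}]=0$.

So the $G\times G$ matrix $g'([X_{ij},Y_{kl}])$ is diagonal and invertible. Therefore

$$r_{g'}(2n+\deg u+\deg u')\ge t^2/C_3.$$

Lemma 3 finishes the proof. ∎

Consider the following condition on $L$.

> **(∗)** There are a functional $f\ne0$, a finite set $T$ of triples $(g,a,b)$, and a constant $C$ such that, for all $n$,
> $$r_f(n)\le C+C\max\{s_{g,a,b}(j):(g,a,b)\in T,\ |j-n|\le C\}.$$

**Corollary 6.** *A graded-simple Lie superalgebra satisfying (∗) has exponential growth or bounded ranks.*

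*Proof.* By (∗) and Proposition 5, there is $C\ge1$ such that whenever $r_f(n)\ge C$, some $n'$ satisfies

$$|n'|\le2|n|+C,\qquad r_f(n')\ge r_f(n)^2/C.$$

If $r_f$ is bounded, Lemma 3 gives bounded ranks. Otherwise choose $n_0$ with $r_f(n_0)\ge2C$, and put $M=|n_0|+C$. Iteration gives integers $n_i$ with

$$|n_i|+C\le2^iM,\qquad r_f(n_i)\ge C\,2^{2^i}.$$

For $2^iM\le m<2^{i+1}M$ we get $\dim L[m]\ge r_f(n_i)\ge2^{m/(2M)}$. ∎

## 4. Bounded ranks force polynomial growth

In Lemma 7 and Proposition 8, $L$ is a **two-sided** graded Lie superalgebra satisfying:

- **(D1)** Some finite set $\mathcal D$ of homogeneous derivations acts irreducibly on $L$.
- **(D2)** There is $c_0$ such that $[L[c_0],L_{[b-c_0,b+c_0]}]\ne0$ for every $b\in\mathbb Z$.

We allow outer derivations for the sake of §5.

**Lemma 7.** *There is $e\ge1$ with the following property. For every nonzero homogeneous $x$ of degree $n$ with $|n|>e$, there is a homogeneous $y\in L$ such that*

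$$[y,x]\ne0,\qquad|\deg y|\le2|n|,\qquad|\deg[y,x]|\le\tfrac34|n|.$$

*Proof.* Let the degrees of $\mathcal D$ lie in $[-d,d]$. We may assume $c_0\ge d$.

First, no nonzero homogeneous $x$ is killed by all homogeneous derivations with degree in $[-d,-1]$ (compare [M1, Lemma 18]). Suppose it were. Let $V$ be the span of the elements $D_k\cdots D_1x$, where $k\ge0$ and the $D_i$ are homogeneous derivations with degree in $[0,d]$. If $D$ has degree in $[-d,-1]$, then $[D,D_k]$ has degree in $[-d,d]$. So induction on $k$ gives $DV\subset V$. Thus $V$ is nonzero, $\mathcal D$-invariant and bounded below, a contradiction.

Second, there is $c$ such that no nonzero homogeneous $z\in L[c_0]$ commutes with $L_{[b-c,b+c]}$, for any $b$. Indeed, by Lemma 1(a) and (1), each $\operatorname{ad}a$ with $a\in L[c_0]$ is a linear combination of operators $w'\circ\operatorname{ad}z\circ w''$, with $w''$ in a fixed finite set of words. Now apply (D2).

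Put $e=4c+d+2$. By symmetry, assume $n>e$. By the first observation, derivations of negative degree carry $x$ to some $z\ne0$ with $0\le\deg z<d$. Their total degree is at least $-n$. By (1) and the second observation, $x$ does not commute with $L_{[b-c-n,\,b+c]}$ for any $b$.

Take $b=-\lfloor n/2\rfloor$. We obtain $y$ with $[y,x]\ne0$, $|\deg y|\le3n/2+c$ and $|\deg[y,x]|\le n/2+c+1/2$. These imply the stated bounds. ∎

**Proposition 8.** *If $L$ also has bounded ranks, then for each $a\in L$ the rank of $\operatorname{ad}a$ on $L[m]$ is $O(m^{15})$.*

*Proof.* A *path* from a nonzero homogeneous $x$ is a sequence of homogeneous elements $y_1,\dots,y_k$ such that

$$0\ne\operatorname{ad}y_k\cdots\operatorname{ad}y_1(x)\in L[e].$$

Its *length* is $k\ge0$ and its *cost* is $\sum|\deg y_i|$. Let $\delta_R(x)$ be the least length of a path from $x$ of cost at most $R$.

The idea is that an element maximizing $\delta_R$ commutes with a subspace of polynomial codimension.

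**Step 1: three inequalities.** Fix a large $m\ge e$. For $R\ge8m$, let $\Delta(R)$ be the maximum of $\delta_R(x)$ over nonzero homogeneous $x\in L[m]$. This is nonincreasing in $R$. Iterating Lemma 7, and using $\sum_{i\ge0}2(3/4)^i=8$ and $(4/3)^3>2$, we get

$$\Delta(8m)\le1+3\log_2m. \tag{4}$$

Since $11(3/4)^9<1$, a nonzero homogeneous $v\in L[11m]$ can be carried to a nonzero element of $L[m]$ in at most nine steps, at cost at most $88m$. Hence

$$\delta_{R+88m}(v)\le\Delta(R)+9. \tag{5}$$

Finally, for homogeneous $x,z\in L[10m]$ with $[x,z]\ne0$,

$$\delta_{R+10m}(x)+\delta_{R+10m}(z)\le\delta_R([x,z])+2. \tag{6}$$

To prove (6), apply a shortest path to $[x,z]$ and expand by the Leibniz rule. Some term $[w'x,w''z]\in L[e]$ is nonzero, where $w',w''$ are complementary subsequences of the path. Then $w'$ followed by the single element $w''z$ is a path from $x$. Likewise, $w''$ followed by $w'x$ is a path from $z$. Both cost at most $R+10m$, and their lengths add up to $\delta_R([x,z])+2$.

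**Step 2: an extremal element.** By (4), the nonnegative integers $\Delta(8m+100mi)$, $i\ge0$, decrease strictly only $O(\log m)$ times. So there is $R=O(m\log m)$ such that $\Delta(R')=\Delta(R)$, where $R'=R+100m$.

Choose a nonzero homogeneous $x\in L[m]$ with $\delta_{R'}(x)=\Delta(R)$. If $z\in L[10m]$ is homogeneous and $[x,z]\ne0$, then (5) and (6) give

$$\Delta(R)+\delta_{R'}(z)\le\delta_{R+88m}([x,z])+2\le\Delta(R)+11 .$$

So $\delta_{R'}(z)\le11$. Therefore $x$ commutes with every element of $L[10m]$ that is killed by all the functionals

$$f\circ\operatorname{ad}y_k\circ\cdots\circ\operatorname{ad}y_1,\qquad k\le11,\quad|\deg y_i|\le R', \tag{7}$$

where $f$ runs over a homogeneous basis of $L[e]^*$.

**Step 3: counting.** For any functional $f$, the space $\{f\circ\operatorname{ad}y:y\in L_n\}$ has dimension at most $\bar r(f)$. By (2), $\bar r(f\circ\operatorname{ad}y)\le2\bar r(f)$ for every homogeneous $y$. By induction, for fixed $f$ and fixed degrees of the $y_i$, the functionals (7) span a space of dimension at most $\prod_{i=0}^{k-1}2^i\bar r(f)$.

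There are $O(R'^{11})$ choices of degrees. Hence $\operatorname{ad}x$ has rank $O(m^{12})$ on $L[10m]$.

**Step 4: returning to small degree.** By (4), there is a path from $x$ of cost at most $8m$ whose length $k$ satisfies $2^k\le2m^3$. Let $x'\in L[e]$ be its nonzero endpoint. By (1), $\operatorname{ad}x'$ has rank $O(m^{15})$ on $L[2m]$.

By Lemma 1(a), $a$ is a linear combination of elements $wx'$, with $w$ in a finite set of words independent of $m$. Another application of (1) proves the proposition. ∎

**Proof of Theorem B.** By Lemma 2, we may assume that $L$ is two-sided. Choose $d$ such that $E=L[d]$ generates $L$. Then $L=[L,L]=[E,L]$, so

$$r_f(n)\le\sum_{a,b}s_{f,a,b}(n-\deg a),$$

where $a,b$ run over a homogeneous basis of $E$. Thus (∗) holds. If $L$ does not have exponential growth, it has bounded ranks by Corollary 6.

The operators $\operatorname{ad}a$, for $a$ in this basis, act irreducibly and have zero common kernel. This gives (D1), and with Lemma 1(c) it gives (D2). By Proposition 8,

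$$\dim L[m]\le\sum_a\operatorname{rank}\big(\operatorname{ad}a|_{L[m]}\big)=O(m^{15}).\qquad∎$$

## 5. Proof of Theorem A

From now on $\operatorname{char}K=0$, and $L$ is a graded-simple Lie algebra that does not have exponential growth. By Mathieu's theorem, it suffices to show that $L$ has polynomial growth.

### 5.1. Two lemmas

**Lemma 9.** *For each $q$ there is $\beta(q)$ with the following property. Let $S$ be a graded-simple Lie algebra of polynomial growth with $\dim S_0\le q$.*

(a) *If $S$ is two-sided, then $\dim S_n\le\beta(q)$ for all $n$.*

(b) *If $S$ is one-sided, there is a nonzero $f\in S_0^*$ such that the form $f([\cdot,\cdot])$ has rank at most $\beta(q)$ on $S\times S$.*

*Proof.* We inspect Mathieu's list. The Witt algebra has components of dimension at most $1$. For a loop algebra, $\operatorname{rank}\mathfrak g\le2\dim\mathfrak g_0\le2q$ by [K2, §8.6]. This bounds $\dim\mathfrak g$ and proves (a).

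A finite-dimensional $S$ has a Cartan subalgebra inside $S_0$. So $S_0\neq0$, and $\dim S$ is bounded in terms of $q$.

If $S$ is of Cartan type in $m$ variables, its diagonal fields $\sum c_ix_i\partial_i$ form a subspace of $S_0$ of dimension at least $m/2$. So $m\le2q$. Let $f$ be the coefficient of a suitable $x_i\partial_i$. Then $f([X,Y])$ depends only on the $2$-jets of $X$ and $Y$ at the origin, which bounds its rank. ∎

The next proof adapts the classical argument for differentiably simple algebras; see [B].

**Lemma 10.** *A two-sided graded Lie algebra $J$ satisfying (D1) and (D2) is graded-simple.*

*Proof.* By Lemma 7, every nonzero graded ideal meets $J[e]$ nontrivially. Choose such an intersection of least dimension. It generates a minimal graded ideal $M$. If $[M,M]=M$, then $M$ is $\mathcal D$-invariant, so $M=J$ and we are done.

Suppose instead that $[M,M]=0$. Call a graded ideal *admissible* if it centralizes $M$ and has a finite series of graded $J$-submodules whose factors are shifts of $M$. Then $M$ is admissible.

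Let $A$ be admissible, let $D\in\mathcal D$, and put $B=A+DA$. This is an ideal, and $D$ induces a surjective $J$-module map $A\to B/A$. So $B$ has a series of the required kind.

The algebra $A$ kills all the factors of its series, so all its brackets of some length $k$ vanish. Applying $D^k$ to such a bracket gives

$$k!\,[Da_1,[\dots,[Da_{k-1},Da_k]\dots]]\in A,$$

because every other term contains an undifferentiated $a_i$. So $B/A$ is nilpotent. If $B\ne A$, then $B$ acts nilpotently on a shift of $M$, and minimality gives $[B,M]=0$. Thus $B$ is admissible.

Iterating and using (D1), we get $[J,M]=0$. The centre of $J$ is then nonzero and $\mathcal D$-invariant, so $J$ is abelian. This contradicts (D2). ∎

### 5.2. Approximating $L$

Let $c$ be so large that $L[c]$ contains two elements whose bracket is nonzero and lies in $L[c]$. By Lemma 1(a), there is $d=d(c)\ge c$ such that words in $\operatorname{ad}L[d]$ generate all of $L[c]$ from any nonzero homogeneous element of $L[c]$. Define:

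- $E_c=L[d]$, and $H_c$ the subalgebra it generates;
- $I_c$, the ideal of $H_c$ generated by $L[c]$;
- $Q_c$, the sum of the graded ideals of $H_c$ properly contained in $I_c$.

Each ideal in this sum vanishes in degrees $[-c,c]$, so $Q_c$ does too. Hence

$$J_c=I_c/Q_c$$

is a nonabelian graded Lie algebra with $J_c[c]=L[c]$. The space $E_c$ acts irreducibly on it by derivations. In particular, $J_c$ is perfect and satisfies (D1). Put $\beta=\beta(\dim L_0)$.

### 5.3. First case: $J_c$ is one-sided for infinitely many $c$

Take such a $J=J_c$, say bounded below. The quotient of $J$ by the ideal generated by $J_{\le0}$ is perfect and positively graded, hence zero. So $J$ is finitely generated as an ideal, and has a graded-simple quotient $S$.

Apply Lemmas 2 and 9(b) to $S$, and pull the functional back to $J_0=L_0$. We see that

$$Z_c=\{f\in L_0^*: f([\cdot,\cdot])\text{ has rank}\le\beta\text{ on }L[c]\times L[c]\}$$

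contains a nonzero element. The sets $Z_c$ are Zariski closed and decreasing, so they stabilize. Hence there is $f\ne0$ such that the graded subspace $\mathfrak k=\{x:f([x,L])=0\}$ has finite codimension in $L$.

The graded dual of $L$ equals $U(L)f$. Filter it by the standard filtration of $U(L)$. The associated graded module is cyclic over the symmetric algebra $S(L)$ and is killed by $\mathfrak k$. It is therefore isomorphic to a quotient $A$ of $S(L/\mathfrak k)$. So $A$ is a finitely generated commutative ℤ-graded algebra with $\dim A_n=\dim L_{-n}$.

By Gordan's lemma, $A_{\ge0}$ and $A_{\le0}$ are finitely generated. Since $\dim A_0<\infty$, both have polynomial growth. Hence so does $L$.

### 5.4. Second case: $J_c$ is two-sided for all large $c$

From here on we use only values of $c$ for which $J_c$ is two-sided. The main task is to establish (∗) without finite generation.

**Lemma 11.** *Write $d=d(c)$ and $E=E_c$. Let $N\subset L$ be a graded $H_c$-submodule, and let $f\in L_k^*$ with $|k|\le c$. Then the rank of $f([z,y])$ on $N_n\times L_{k-n}$ is at most*

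$$\dim E+\sum_{a,j,g}\Big(\text{rank of }g([z,[a,y]])\text{ on }N_j\times L_{k-n}\Big).$$

*Here $a$ runs over a homogeneous basis of $E$, $|j-n|\le d$, and $g$ runs over a homogeneous basis of $L[c+2d]^*$.*

*Proof.* We may assume $L_k\ne0$. Put $U=U(H_c)$ and $M=J_c$. Then $L_k=M_k$ is a simple $U_0$-module.

*Claim 1: $U_0$ is spanned by words in homogeneous elements of $E$ whose partial sums of degrees all lie in $[-d,d]$.*

The bracket of a negative letter and a nonnegative letter lies in $E$. So, modulo shorter words, these two kinds of letters can be shuffled freely. Apply a negative letter when the running sum is positive, and a nonnegative letter otherwise. The required letter is available because the total degree is zero. Induction on the length proves the claim.

*Claim 2: $\mu:=\dim\operatorname{Hom}_{U_0}(N_n,M_k)\le\dim E$.*

By Schur's lemma, a basis of this space gives a surjection $\psi:N_n\to M_k^{\oplus\mu}$. For $j\in\mathbb Z$, consider the map

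$$U_jN_n\to M_{k+j}^{\oplus\mu},\qquad\sum u_iz_i\mapsto\sum u_i\psi(z_i).$$

It is well defined. Indeed, if $\sum u_iz_i=0$, then the right side is killed by $U_{-j}$, so it is zero by irreducibility of $M$. The map is also onto. By Lemma 1(c), we can choose $j$ with $|n+j|\le d$ and $M_{k+j}\ne0$. Then $\mu\le\dim N_{n+j}\le\dim E$.

Now let $Y$ be the space of $y\in L_{k-n}$ such that $[N_j,[E,y]]=0$ whenever $|j-n|\le d$. Its codimension is at most the sum in the statement. By Claim 1 and the Jacobi identity, $\operatorname{ad}y:N_n\to L_k$ is $U_0$-linear for every $y\in Y$. By Claim 2, these maps span a space of dimension at most $\dim E$. ∎

**Condition (∗) holds.** Fix $c$ and a nonzero $f\in L_k^*$ with $|k|\le c$. Put $\tilde c=c+2d(c)$ and $\tilde N=[E_{\tilde c},L]$. This is an $H_{\tilde c}$-submodule containing $[E_c,L]$.

Apply Lemma 11 with $N=L$. Up to an additive constant, it bounds $r_f(n)$ by a sum of boundedly many ranks of forms

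$$g([w,z])\quad\text{on }\tilde N\times L_j,\qquad g\in L[\tilde c]^*,\quad|j-n|\le d(c).$$

Apply Lemma 11 to each of these forms, with $\tilde c$ and $\tilde N$ in place of $c$ and $N$. Up to an additive constant, each rank is at most a sum of boundedly many ranks of forms $g'([w,[b,z]])$ on $\tilde N\times L_j$. Here $g'$ and $b$ lie in fixed finite sets.

Finally, $\tilde N=\sum_a[a,L]$, where $a$ runs over a homogeneous basis of $E_{\tilde c}$. So each of the last ranks is at most $\sum_as_{g',b,a}(j)$. This proves (∗).

By Corollary 6, $L$ has bounded ranks. So does every $J_c$, since its functionals pull back to $I_c$ and extend to $L$.

**Conclusion.** Let $c'\ge d(c)$. Then $H_c\subset I_{c'}$ and $I_c\cap Q_{c'}\subset Q_c$. So $J_c$ is a graded $H_c$-subquotient of $J_{c'}$, and $E_c$ acts on $J_{c'}$ by inner derivations.

The operators of $E_c$ have zero common kernel on $J_c$. By Lemma 1(c), the support of $J_c$ has bounded gaps. Hence $J_{c'}$ satisfies (D2). This has two consequences.

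- By Proposition 8, each element of $E_c$ has rank $O(m^{15})$ on $J_{c'}[m]$, and hence on $J_c[m]$. Since their common kernel on $J_c$ is zero, $J_c$ has polynomial growth.
- By Lemma 10, $J_{c'}$ is graded-simple.

Thus, for all large $c$, the algebra $J_c$ is graded-simple, two-sided and of polynomial growth, with degree-zero component $L_0$. Lemma 9(a) gives

$$\dim L_n=\dim(J_c)_n\le\beta\qquad\text{for }|n|\le c.$$

Since $\beta$ does not depend on $c$, the components of $L$ have bounded dimension. This completes the proof of Theorem A. ∎
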